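\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ee}{{\mathrm e}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}

\title[Monotone Hamiltonian manifolds with a given polytope]{Finiteness for monotone Hamiltonian manifolds with a given moment polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moment polytope of a closed monotone symplectic manifold with a Hamiltonian torus action with isolated fixed points determines its isotropy weights, integral cohomology ring and Chern classes up to finitely many possibilities. The torus may have any rank, and no K\"ahler or GKM condition is imposed. For a circle action in dimension $2n$ whose finite stabilizers have order at most $W$, the total Betti number is at most $8(262\,nW^2)^n$. The proof extracts Hodge--Riemann relations from equivariant quantum cohomology and turns them into estimates that do not depend on the number of fixed points.
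\end{abstract}

\maketitle

\section{Introduction}

The moment image of a closed connected Hamiltonian torus manifold is a convex polytope \cite{atiyah,GS}, and a toric manifold is determined by it \cite{delzant}. For a smaller torus the polytope carries much less information. The moment image of a circle action is an interval, and it shows only two of the fixed points.

A symplectic manifold is monotone if $[\omega]=c_1$. The K\"ahler examples are the Fano manifolds, which form a bounded family in each dimension \cite{KMM}. Monotone symplectic manifolds in general do not \cite{FP}, but one expects boundedness to return in the presence of a Hamiltonian action with isolated fixed points. Konstantis, Sabatini and Zoller ask whether such spaces lie in finitely many complex cobordism classes in each dimension, whether their moment polytopes are bounded, and whether there are explicit bounds for their Chern numbers \cite[Questions (A), (B), (C)]{KSZ}. They obtain such results for GKM$_3$ actions with a fixed Euler characteristic. Earlier finiteness results concern large index or low dimension, for instance \cite{GHS,cho,GLS}.

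Here we settle the finiteness problem for a given moment polytope, for all actions with isolated fixed points. The polytope determines the weights, the integral cohomology ring and the Chern classes up to finitely many choices (Corollary \ref{cor:polytope}), and it gives explicit bounds for the Betti and Chern numbers (Theorem \ref{thm:bounds}). So a bound as in Question (B) always yields positive answers to (A) and (C), and the Euler characteristic is bounded as a conclusion rather than assumed. In particular (A) and (C) have positive answers, in every dimension, for circle actions with bounded finite stabilizers. We do not obtain bounds that depend on the dimension alone.

The difficulty is that a fixed point $p$ enters the localization formula through $1/e_p$, where $e_p$ is the product of its weights, and these terms have both signs. Arbitrarily many fixed points could a priori cancel each other. We show that the cancellation is limited:
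\[
\sum_p\frac{1}{|e_p|}\le 8\cdot 131^n\int_M\omega^n .
\]
The proof uses the shift operators of \cite{seidel,BMO,iritani}. We regard the equivariant parameter as a derivative in a new variable, as in \cite{fourier}, and apply Mochizuki's theory of harmonic bundles to the resulting connection. The estimate then comes from the Ahlfors--Schwarz lemma, used as for period maps in \cite{GSch,simpson}.

Section \ref{sec:prelim} collects what we need about equivariant and quantum cohomology. In Section \ref{sec:pol} we construct a family of polarizations, and in Section \ref{sec:est} we estimate the associated norms. The bounds and the finiteness statements are proved in Section \ref{sec:main}, and Section \ref{sec:final} discusses the hypotheses.

\section{Preliminaries}\label{sec:prelim}

Throughout, $(M^{2n},\omega)$ is closed and connected, $n\ge1$ and $[\omega]=c_1$. Until Corollary \ref{cor:polytope}, a circle acts on $M$ with moment map $\Phi$ and finite fixed set $P$.

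Let $w_{p,1},\dots,w_{p,n}$ be the weights at $p\in P$. Write $e_p$ for their product, $e_p^-$ for the product of the negative ones, and $\lambda_p$ for the number of negative ones. Signs are chosen so that $\Phi$ has Morse index $2\lambda_p$ at $p$. By monotonicity we may normalize $\Phi(p)=-\sum_iw_{p,i}$. Put
\[
L=\max\Phi-\min\Phi,\qquad W=\max_{p,i}|w_{p,i}|,\qquad \nu=\max\Phi-\Phi .
\]
The numbers $\nu_p=\nu(p)$ lie in $\{0,\dots,L\}$, and $W$ is the largest order of a finite stabilizer.

\begin{lemma}\label{lem:LW}
We have $2n\le L\le 2nW$ and $W\le L$.
\end{lemma}

\begin{proof}
The first two inequalities follow from the weights at the two extrema. Let $w$ be a weight at $p$. The component through $p$ of the fixed set of $\ZZ/|w|\ZZ$ is a closed invariant symplectic submanifold of positive dimension, so $\Phi$ is not constant on it. The weights of $M$ at its two extrema agree modulo $w$. Hence the values of $\Phi$ there differ by a nonzero multiple of $w$.
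\end{proof}

Let $V=\RR^P$, with standard basis $(\delta_p)$. Restriction to $P$ embeds $H=H^*_{S^1}(M;\RR)$ in $V[u]$, where a character of weight $w$ has Chern class $wu$. The class $\Omega=c_1^{S^1}+(\max\Phi)u$ extends $[\omega]$ and restricts to $\nu_pu$ at $p$. Define
\[
\Lambda_k=\{x\in\ZZ^P : xu^k\in H^{2k}_{S^1}(M;\ZZ)\},\qquad F_k=\Lambda_k\otimes\RR\subset V .
\]
By equivariant Morse theory \cite{kirwan,tolman}, $H^*_{S^1}(M;\ZZ)=\bigoplus_k\Lambda_ku^k$, and its quotient by $u$ is $H^*(M;\ZZ)$. Moreover there are vectors $\tau_p\in\ZZ^P$ such that those with $\lambda_p\le k$ form a basis of $\Lambda_k$, with
\begin{equation}\label{eq:tau}
\tau_p(p)=e_p^-,\qquad \tau_p(p')=0\quad\text{if } p'\ne p \text{ and } \nu_{p'}\ge\nu_p .
\end{equation}
Thus $0=F_{-1}\subset F_0\subset\dots\subset F_n=V$, and $F_0$ is spanned by $\mathbf 1=(1,\dots,1)$. Let $A$ be the diagonal operator with entries $\nu_p$. Multiplication by $\Omega$ shows that $AF_k\subset F_{k+1}$.

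For a positive function $g$ on $\{0,\dots,L\}$, put
\[
h_g(x,y)=\sum_{p\in P}\frac{g(\nu_p)\,x_py_p}{e_p}.
\]
By the localization formula \cite{AB} and a dimension count, $F_k$ and $F_{n-1-k}$ are each other's orthogonal complements for $g=1$.

\begin{definition}
A form on $F_k$ has \textbf{standard signature} if its positive and negative indices are the numbers of points $p$ with $\lambda_p\le k$ for which $\lambda_p$ is even and odd, respectively. The function $g$ is \textbf{polarizing} if $h_g$ has standard signature on every $F_k$.
\end{definition}

If $g$ is polarizing, then $V$ is the $h_g$-orthogonal sum of the spaces $G_k=F_k\cap F_{k-1}^\perp$, and $(-1)^kh_g$ is positive definite on $G_k$. The orthogonal sum of these positive forms is the \textbf{Hodge inner product} of $g$.

\begin{lemma}\label{lem:limit}
Suppose that $g$ varies so that $g(t)/g(t+1)\to0$ for $0\le t<L$. Then
\[
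g(\nu_p)^{-1/2}g(A)^{1/2}\tau_p\longrightarrow e_p^-\delta_p .
\]
In particular $g(A)^{1/2}F_k$ converges to the span of the $\delta_p$ with $\lambda_p\le k$, and $g$ is eventually polarizing.
\end{lemma}

\begin{proof}
The limit follows from \eqref{eq:tau}. The last claim holds because $e_p$ has sign $(-1)^{\lambda_p}$.
\end{proof}

We now recall equivariant quantum cohomology. Let $z$ and $q$ be variables of degree $2$, and count a sphere of Chern number $d$ with weight $q^d$. By monotonicity all the series below with coefficients in $H$ are finite.

\begin{enumerate}[(Q1)]
\item Quantum multiplication by $\Omega$ is an $\RR[u,q]$-linear operator $U$ of degree $2$ on $H[q]$. It is self-adjoint for the equivariant Poincar\'e pairing, and $U\equiv uA$ modulo $q$. The \textbf{quantum connection} is $\nabla=zq\partial_q+U$.
\item The \textbf{shift operator} $S$ is an $\RR[z,q^{\pm1}]$-linear bijection of $H[z,q^{\pm1}]$ of degree $2\max\Phi$. It satisfies $Su=(u+z)S$ and $S\nabla=\nabla S$.
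\item In the basis $(\delta_p)$ one has $S=Z_1S_0Z_2$. Here $Z_1,Z_2$ are matrices over $\RR(u,z)[[q]]$ that are congruent to the identity modulo $q$, and
\[
(S_0x)_p(u)=q^{\nu_p}R_p\,x_p(u+z),\qquad
R_p=\prod_{i=1}^n\frac{\prod_{c\le0}(w_{p,i}u+cz)}{\prod_{c\le w_{p,i}}(w_{p,i}u+cz)} .
\]
In particular $S$ preserves $H[z,q]$.
\end{enumerate}

For (Q1) and (Q2) on monotone symplectic manifolds see \cite{LJ,GMP}. We have multiplied the usual degree zero shift operator by $q^{\max\Phi}$, which compensates for using $\Omega$ in place of $c_1^{S^1}$.

Property (Q3) is the standard localization formula for shift operators \cite{BMO}, \cite[Section 3]{iritani}. It is an instance of virtual localization, for which see \cite{CL,hirschi} in the symplectic category. Indeed $S$ counts sections of $(M\times S^3)/S^1\to\CC P^1$, equivariantly for a two-torus. A fixed stable section consists of the constant section through some $p\in P$, with possibly empty trees of spheres attached in the fibres over $0$ and $\infty$. The normal bundle of the constant section contributes $q^{\nu_p}R_p$. The trees in the two fibres contribute $Z_1$ and $Z_2$, and a nonempty tree carries a positive power of $q$.

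\section{Polarizations from the quantum connection}\label{sec:pol}

The goal of this section is Proposition \ref{prop:pol}, which provides a half-line of polarizing functions. We first show that a certain connection on $(\CC^*)^2$ is semisimple, and then study its residues.

\subsection{Semisimplicity}

Set $z=1$ and write $a$ for $u$. Let $K=\RR(a)$, let $E=H[q^{\pm1}]$, and let $E_K=K[q^{\pm1}]^P$ be the localization of $E$. By a submodule of $E_K$ we mean a $K[q^{\pm1}]$-submodule that is stable under $\nabla$ and $S^{\pm1}$.

Put $\nabla_0=q\partial_q+aA$. The numbers $d+a(\nu_p-\nu_{p'})$ with $d\ge1$ are nonzero in $K$. Hence there is a unique matrix $J$ over $K[[q]]$ with $J\equiv1$ modulo $q$ and $J\nabla=\nabla_0J$.

\begin{lemma}\label{lem:J}
We have $JSJ^{-1}=S_0$.
\end{lemma}

\begin{proof}
Write $JSJ^{-1}=X\sigma$, where $X$ is a matrix over $K((q))$ and $\sigma$ is the substitution $a\mapsto a+1$. Commutation with $\nabla_0$ gives
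\[
q\partial_qX_{pp'}=\bigl(\nu_{p'}(a+1)-\nu_pa\bigr)X_{pp'}.
\]
So $X=q^AX_0$, where $X_0$ is independent of $q$ and preserves the eigenspaces of $A$. By (Q3) we have $q^AX_0Z_2'=Z_1'q^A\operatorname{diag}(R_p)$ for some $Z_1',Z_2'\equiv1$ modulo $q$. In the diagonal block belonging to the eigenvalue $t$, compare the coefficients of $q^t$. This gives $X_0=\operatorname{diag}(R_p)$.
\end{proof}

\begin{proposition}\label{prop:ss}
Every submodule of $E_K$ has a complementary submodule.
\end{proposition}

\begin{proof}
On $K((q))^P$ consider the nondegenerate pairing
\[
B(x,y)=\sum_p\frac{x_p(a,q)\,y_p(-a,-q)}{e_p}.
\]
The entries of $U$ in the basis $(\delta_p)$ are homogeneous of degree one in $(a,q)$, so $U(-a,-q)=-U(a,q)$. Since $U$ is self-adjoint,
\[
q\partial_qB(x,y)=B(\nabla x,y)+B(x,\nabla y).
\]
The same identity holds for $\nabla_0$. By the uniqueness of $J$, it follows that $J$ preserves $B$.

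The factor of $R_p$ belonging to a weight $w$ is $1/\prod_{c=1}^{w}(wa+c)$ if $w>0$, and $\prod_{c=w+1}^{0}(wa+c)$ if $w<0$. In both cases the substitution $a\mapsto-a-1$ multiplies it by $(-1)^w(a+1)/a$. As $\nu_p-\sum_iw_{p,i}=\max\Phi$, Lemma \ref{lem:J} gives
\[
B(x,Sy)(a+1,q)=(-1)^{\max\Phi}\Bigl(\frac{a+1}{a}\Bigr)^nB(Sx,y)(a,q).
\]
Therefore the orthogonal complement of a submodule $E'$ is a submodule.

We claim that $B$ is nondegenerate on $E'$. The subspace $J(E'\otimes K((q)))$ is stable under $\nabla_0$. The rank one connections $q\partial_q+ta$ are pairwise non-isomorphic and have endomorphism ring $K$. So this subspace is $V'\otimes K((q))$ for an $A$-stable subspace $V'\subset K^P$. By Lemma \ref{lem:J}, $V'$ is a difference submodule of the sum of the rank one difference modules $x(a)\mapsto R_p(a)x(a+1)$.

The sum of the orders of $R_p$ at all integers is an isomorphism invariant of such a module, and it equals $2\lambda_p-n$. Hence $V'$ is the sum of its intersections with the mutually orthogonal spaces $K^{P_k}$, where $P_k=\{p:\lambda_p=k\}$. A nonzero $x\in K^{P_k}$ has an expansion $a^j(\xi+O(a))$ with $\xi$ real and nonzero, and
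\[
B(x,x)=(-1)^ja^{2j}\Bigl(\sum_{p\in P_k}\frac{\xi_p^2}{e_p}+O(a)\Bigr).
\]
This is nonzero because these $e_p$ all have the same sign. The claim follows.

Thus $E'\oplus E'^\perp$ is a submodule of full rank. The quotient of $E_K$ by it is a finitely generated torsion $K[q^{\pm1}]$-module with a connection, and so it vanishes.
\end{proof}

Fix an integer $m>L$ and let $H_m=H/u^mH$.

\begin{proposition}\label{prop:N}
There is a flat logarithmic connection on a trivial bundle over $\CC^2$, with poles along the two axes, such that:
\begin{enumerate}[(a)]
\item the fibre at the origin is $H_m\otimes\CC$, and the residues there are multiplication by $\Omega$ and by $u$;
\item the restriction to $(\CC^*)^2$ is semisimple as an algebraic connection.
\end{enumerate}
\end{proposition}

\begin{proof}
Restore $z$ for a moment, and let $y$ be a variable of degree $2(m-\max\Phi)>0$. The map $u^m-yS$ is a homogeneous endomorphism of $H[z,q,y]$, which is a graded free $\RR[z,q,y]$-module that is bounded below. Modulo $(z,q,y)$ this map is injective with cokernel $H_m$. By the graded Nakayama lemma its cokernel is free of rank $\dim H_m$. Setting $z=1$, we get a free $\RR[q,y]$-module $\cN$.

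The operators $\nabla$ and $\nabla_y=y\partial_y+a$ commute with each other and with $a^m-yS$. They define a flat logarithmic connection on $\cN$, and (a) holds for its complexification.

Let $\cN^\circ=\cN[q^{-1},y^{-1}]$. The operator $Y=a^mS^{-1}$ is injective on $E$ and bijective on $E_K$, and it satisfies $Ya=(a-1)Y$. The map $y^kx\mapsto Y^kx$ identifies
\[
\cN^\circ\cong\bigcup_{k\ge0}Y^{-k}E\subset E_K .
\]
Under this identification $y$ acts by $Y$ and $\nabla_y$ acts by $a$.

No nonzero quotient connection of $\cN^\circ$ is a torsion $\RR[a]$-module. Indeed, in a torsion quotient the image of $E$ is killed by some nonzero polynomial $f(a)$, because $E$ is finitely generated over $\RR[a,q^{\pm1}]$. For $k\ge0$ the image of $Y^kE\subset E$ is then killed by both $f(a)$ and $f(a-k)$. These are coprime for large $k$. Since $Y$ acts invertibly, the quotient is zero.

By Proposition \ref{prop:ss} we can write $E_K=\bigoplus_iE_i$ with each $E_i$ simple. The connection $\cN^\circ$ has finite length, so each nonzero subconnection $\cN^\circ\cap E_i$ contains a simple one, say $\cN_i$. Then $K\cN_i=E_i$. So $\cN^\circ/\bigoplus_i\cN_i$ is a torsion $\RR[a]$-module, and it vanishes. Hence $\cN^\circ$ is semisimple, and so is its complexification.
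\end{proof}

\subsection{Hodge--Riemann relations}

We use two results from Hodge theory.

\begin{theorem}[Mochizuki]\label{thm:M}
Consider an algebraic flat logarithmic connection on $\CC^2$ with poles along the axes and nilpotent residues $N_1,N_2$ at the origin. If its restriction to $(\CC^*)^2$ is semisimple, then the weight filtration of $N_1+bN_2$ is the same for all real $b>0$.
\end{theorem}

This combines two theorems. By \cite[Chapter 16]{wild}, a semisimple algebraic connection carries a pluriharmonic metric adapted to its Deligne--Malgrange filtration. Near the origin our connection is regular with unipotent monodromy, so there the harmonic bundle is tame and nilpotent, with trivial parabolic structure. For such bundles the weight filtration is constant on the positive cone \cite[Section 1.2]{tame}.

\begin{theorem}[{Cattani \cite[Theorem 4.2]{cattani}}]\label{thm:C}
Let $\mathcal H$ be an evenly graded real Poincar\'e duality algebra with top degree $2d$. Suppose that every element of a convex cone in $\mathcal H^2$ satisfies the hard Lefschetz theorem and the Hodge--Riemann relations. Then any product of $d-2k$ elements of the cone maps $\mathcal H^{2k}$ isomorphically onto $\mathcal H^{2(d-k)}$.
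\end{theorem}

\begin{proposition}\label{prop:pol}
Let $f$ be a real polynomial of degree $L$ with $L$ distinct negative roots and $f(0)>0$. Then $g_s(t)=f(t)\ee^{st}$ is polarizing for every $s>0$.
\end{proposition}

\begin{proof}
Put $d=n+m-1$. For $k\le d/2$ we have
\[
H_m^{2k}=F_k,\qquad H_m^{2(d-k)}=V/F_{n-1-k},
\]
with $F_j=0$ for $j<0$. So $H_m$ is a Poincar\'e duality algebra with top degree $2d$ and integration map $x\mapsto\sum_px_p/e_p$. The form that a product $\prod_{i=1}^{d-2k}(\Omega+b_iu)$ defines on $H_m^{2k}$ is
\begin{equation}\label{eq:mixed}
h_g|_{F_k},\qquad g(t)=\prod_{i=1}^{d-2k}(t+b_i).
\end{equation}

Take all $b_i=1$. For $k\ge n$ the form \eqref{eq:mixed} has standard signature, since $F_k=V$. For $k<n$ it has standard signature once $m$ is large, by Lemma \ref{lem:limit}. Thus $\Omega+u$ satisfies hard Lefschetz on $H_m$. Comparing the signatures in consecutive degrees shows that it also satisfies the Hodge--Riemann relations.

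Hard Lefschetz says that the weight filtration is the filtration by degree. By Proposition \ref{prop:N} and Theorem \ref{thm:M}, it therefore holds for $\Omega+bu$ for all $b>0$. The Hodge--Riemann relations follow by continuity. By Theorem \ref{thm:C}, the form \eqref{eq:mixed} is nondegenerate for all $b_i>0$. By continuity again, it has standard signature.

Now fix $s>0$ and $k<n$, and put $r=d-2k-L$. Let $f_r$ be the polynomial of degree at most $L$ with
\[
f_r(t)\,(1+st/r)^r=f(t)\ee^{st}\qquad\text{for } t=0,\dots,L .
\]
As $m\to\infty$ we have $f_r\to f$, so $f_r$ eventually has $L$ negative roots. Then $g_s$ agrees on $\{0,\dots,L\}$ with a positive multiple of a function as in \eqref{eq:mixed}. Hence $h_{g_s}$ has standard signature on $F_k$.
\end{proof}

\section{Estimates for the Hodge norm}\label{sec:est}

Fix $f$ as in Proposition \ref{prop:pol} and write $h_s=h_{g_s}$. Let $\langle\ ,\ \rangle_s$ and $\|\cdot\|_s$ be the Hodge inner product and norm of $g_s$, extended to $V\otimes\CC$. Adjoints and operator norms refer to this inner product, and we omit the subscript $s$ when it is clear. We will compare $\|\cdot\|_s$ with a diagonal norm, with constants that do not involve $\dim V$.

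The operator $A$ is $h_s$-self-adjoint and raises the filtration by at most one. Hence
\[
A=A_0+\theta-\theta^*,
\]
where $A_0=A_0^*$ preserves each $G_k$, and $\theta$ is a sum of maps $\theta_k\colon G_k\to G_{k+1}$. We identify $G_k$ with the fixed space $\Gr_k=F_k/F_{k-1}$. On $\bigoplus_k\Gr_k$ the operator $\theta$ is induced by $A$, so it does not depend on $s$.

\begin{lemma}\label{lem:ode}
For a fixed $x\in V$,
\begin{equation}\label{eq:norm}
\frac{d}{ds}\|x\|_s^2=\langle Ax,x\rangle-\langle(\theta+\theta^*)x,x\rangle .
\end{equation}
On the fixed spaces $\Gr_k$,
\begin{equation}\label{eq:toda}
\frac{d}{ds}\langle x,y\rangle_s=\langle A_0x,y\rangle,\qquad \frac{dA_0}{ds}=C:=\theta\theta^*-\theta^*\theta .
\end{equation}
\end{lemma}

\begin{proof}
We have $h_s'=h_s(A\cdot,\cdot)$. Let $\Pi_k$ be the $h_s$-orthogonal projection onto $F_k$. Differentiating $h_s((1-\Pi_k)x,y)=0$ for $y\in F_k$ gives
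\[
\Pi_k'=\Pi_kA(1-\Pi_k)=-\theta_k^* .
\]
The operator $\Theta=(-1)^n+2\sum_{k<n}(-1)^k\Pi_k$ acts on $G_k$ by $(-1)^k$. So $\|x\|^2=h_s(\Theta x,x)$ and $\Theta'=-2\Theta\theta^*$, which gives \eqref{eq:norm}.

A fixed class in $\Gr_k$ has a representative $x_k=(1-\Pi_{k-1})x\in G_k$, with $x\in F_k$ fixed. Its derivative $x_k'=\theta^*x_k$ lies in $F_{k-1}$, which is $h_s$-orthogonal to $G_k$. This gives the first identity in \eqref{eq:toda}. The class of $A_0x_k$ is represented by $\Pi_kAx_k$. Modulo $F_{k-1}$, the derivative of this vector is $-\theta^*\theta x_k+\theta\theta^*x_k$.
\end{proof}

\begin{proposition}\label{prop:ahlfors}
For all $s>0$ we have $\|\theta\pm\theta^*\|\le n/s$.
\end{proposition}

\begin{proof}
Let $r_k(s)=\|\theta_k\|^2$ and $c_k=(k+1)(n-k)$. Both vanish for $k=-1$ and $k=n$, and $2c_k-c_{k-1}-c_{k+1}=2$. We first show that $r_k\le c_k/s^2$.

Take $0<\alpha<\beta$, put $\ell=\pi/(\beta-\alpha)$, and let $\rho(s)=\ell^2/\sin^2(\ell(s-\alpha))$. Then $(\log\rho)''=2\rho$, and $\rho$ tends to infinity at both ends of $(\alpha,\beta)$. Let $\mu$ be the supremum of $r_k/(c_k\rho)$ over $0\le k<n$ and $s\in(\alpha,\beta)$. If $\mu>0$, it is attained at some $(k,s_0)$. At $s_0$, choose unit vectors $x\in\Gr_k$ and $y\in\Gr_{k+1}$ with $\theta x=\sqrt{r_k}\,y$ and $\theta^*y=\sqrt{r_k}\,x$.

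With $A_0$ and $C$ evaluated at $s_0$, define for $\zeta\in\CC$ a vector and a linear form
\[
x_\zeta=\ee^{-\zeta A_0/2}x,\qquad \eta_\zeta=\langle\ee^{\zeta A_0/2}\,\cdot\,,y\rangle_{s_0}.
\]
Measure their norms at $s=s_0+\varepsilon$, where $\varepsilon=\operatorname{Re}\zeta$. By \eqref{eq:toda}, the inner product at $s$ is given in terms of the one at $s_0$ by the operator $\ee^{\varepsilon A_0}+\varepsilon^2C/2+O(\varepsilon^3)$. Hence
\[
\|x_\zeta\|^2=1+\tfrac{\varepsilon^2}{2}\langle Cx,x\rangle+O(|\zeta|^3),\qquad
\|\eta_\zeta\|^2=1-\tfrac{\varepsilon^2}{2}\langle Cy,y\rangle+O(|\zeta|^3).
\]
The function
\[
\psi(\zeta)=\log|\eta_\zeta(\theta x_\zeta)|^2-\log\|x_\zeta\|^2-\log\|\eta_\zeta\|^2
\]
is at most $\log r_k(s_0+\varepsilon)$, with equality at $\zeta=0$. So $\psi-\log\rho(s_0+\varepsilon)$ has a local maximum at $0$. The first term of $\psi$ is harmonic near $0$. Taking Laplacians at $0$, we get
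\[
2\rho\ \ge\ \langle Cy,y\rangle-\langle Cx,x\rangle\ \ge\ 2r_k-r_{k+1}-r_{k-1}\ \ge\ 2\mu\rho .
\]
Thus $\mu\le1$. Letting $\alpha\to0$ and $\beta\to\infty$ gives $r_k\le c_k/s^2$.

The symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $\sqrt{c_k}$ has norm $n$. It is the sum of the raising and lowering operators in the irreducible representation of $\mathfrak{sl}_2$ of dimension $n+1$. Applying this bound to the norms of the components of a vector proves the proposition.
\end{proof}

The next proposition is where we use that the eigenvalues of $A$ are integers.

\begin{proposition}\label{prop:compare}
For $0<s\le\pi n$ and $x\in V$,
\[
\sum_p\frac{g_s(\nu_p)\,x_p^2}{|e_p|}\le\kappa(s)\,\|x\|_s^2,\qquad \kappa(s)=8\Bigl(\frac{48n}{s}\Bigr)^n .
\]
\end{proposition}

\begin{proof}
Put $|x|_s=\|\ee^{-sA/2}x\|_s$. This is the Hodge norm of the filtration $\ee^{sA/2}F_\bullet$ for the fixed form $h_f$. By Lemma \ref{lem:limit}, as $s\to\infty$ its square converges to
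\[
|x|_\infty^2=\sum_p\frac{f(\nu_p)\,x_p^2}{|e_p|}.
\]
It suffices to prove that $|x|_\infty^2\le\kappa(s)|x|_s^2$, and then to replace $x$ by $\ee^{sA/2}x$. By \eqref{eq:norm},
\begin{equation}\label{eq:drift}
\frac{d}{ds}|x|_s^2=-\langle(\theta+\theta^*)y,y\rangle,\qquad y=\ee^{-sA/2}x .
\end{equation}
With $s_1=\pi n$, Proposition \ref{prop:ahlfors} gives
\begin{equation}\label{eq:small}
|x|_{s_1}^2\le(s_1/s)^n|x|_s^2\qquad\text{for } s\le s_1 .
\end{equation}

Now let $s\ge s_1$. Since $iA_0$ is skew-Hermitian,
\begin{equation}\label{eq:rot}
\|\ee^{i\varphi A}\|\le\exp(|\varphi|\,\|\theta-\theta^*\|)\le\ee\qquad\text{for }|\varphi|\le\pi .
\end{equation}
Suppose that $Ax=tx$, so that also $Ay=ty$. The operator
\[
T=\frac{i}{2\pi}\int_{-\pi}^{\pi}(\pi\operatorname{sgn}\varphi-\varphi)\,\ee^{i\varphi(A-t)}\,d\varphi
\]
acts by $1/(t-t')$ on the eigenspace of $A$ with eigenvalue $t'\ne t$. By \eqref{eq:rot}, $\|T\|\le\pi\ee/2$.

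Let $\gamma$ act on $G_k$ by $k$. Then $(\theta+\theta^*)y=[\gamma,A]y=(t-A)\gamma y$ lies in the image of $t-A$. So this vector equals $(t-A)v$, where $v=T(\theta+\theta^*)y$. Also $(t-A^*)y=(A-A^*)y=2(\theta-\theta^*)y$. Therefore
\[
|\langle(\theta+\theta^*)y,y\rangle|=2|\langle v,(\theta-\theta^*)y\rangle|\le\frac{\pi\ee\,n^2}{s^2}\|y\|^2 .
\]
Integrating \eqref{eq:drift} over $[s_1,\infty)$ gives $|x|_\infty^2\le\ee^{\ee n}|x|_{s_1}^2$ for every eigenvector $x$.

Finally, decompose an arbitrary $x$ as a sum $\sum_tx_t$ of eigenvectors. By Parseval's identity and \eqref{eq:rot},
\[
|x|_\infty^2=\sum_t|x_t|^2_\infty\le\ee^{\ee n}\sum_t|x_t|_{s_1}^2
=\frac{\ee^{\ee n}}{2\pi}\int_{-\pi}^{\pi}|\ee^{i\varphi A}x|_{s_1}^2\,d\varphi\le\ee^{\ee n+2}|x|_{s_1}^2 .
\]
Combine this with \eqref{eq:small}, using $\ee^2<8$ and $\pi\ee^{\ee}<48$.
\end{proof}

\begin{lemma}\label{lem:det}
Let $D_k(s)$ be the Gram determinant of the basis $(\tau_p)_{\lambda_p\le k}$ for $\langle\ ,\ \rangle_s$. Then
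\[
D_k(s)\le\prod_{\lambda_p\le k}\frac{g_s(\nu_p)\,(e_p^-)^2}{|e_p|}.
\]
\end{lemma}

\begin{proof}
Up to a constant, $D_k$ is the product of the Gram determinants of fixed bases of $\Gr_0,\dots,\Gr_k$. By \eqref{eq:toda},
\[
(\log D_k)''=\sum_{j\le k}\operatorname{tr}C|_{\Gr_j}=-\operatorname{tr}\theta_k^*\theta_k\le0 .
\]
So the logarithm of the ratio of the two sides is concave in $s$. Since $D_k$ is the absolute value of the Gram determinant for $h_s$, this logarithm tends to $0$ as $s\to\infty$, by Lemma \ref{lem:limit}. A concave function with a finite limit at infinity is bounded above by that limit.
\end{proof}

\section{Why the polytope leaves only finitely many possibilities}\label{sec:main}

We now apply the estimates, first to the unit class and then to the lattices $\Lambda_k$.

\begin{theorem}\label{thm:bounds}
Let $M^{2n}$ be a closed connected symplectic manifold with $[\omega]=c_1$, and with a Hamiltonian circle action with finite fixed set $P$. Let $L$ be the length of the moment image and $W$ the largest absolute value of a weight, so that $W\le L\le2nW$. Then:
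\begin{enumerate}[(a)]
\item $\sum_p1/|e_p|\le8\cdot131^n\int_M\omega^n$ and $\sum_p1/|e_p|\le8(131L)^n$;
\item $\int_M\omega^n\le3\sqrt n\,L^n$;
\item $\dim H^*(M;\RR)=|P|\le8(131LW)^n\le8(262\,nW^2)^n$;
\item every Chern number of $M$ has absolute value at most $8(131\,nLW)^n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\mathbf1\in G_0$, we have $\|\mathbf 1\|_s^2=h_s(\mathbf1,\mathbf1)=D_0(s)$. Apply Proposition \ref{prop:compare} to $\mathbf1$, and Lemma \ref{lem:det} with $k=0$. Take $f(t)=\prod_{j=1}^L(1+t/(jb))$ and let $b\to\infty$, so that $f\to1$. For $0<s\le\pi n$ we obtain
\begin{equation}\label{eq:main}
\sum_p\frac1{|e_p|}\le\kappa(s)\sum_p\frac{\ee^{s\nu_p}}{e_p},\qquad \sum_p\frac{\ee^{s\nu_p}}{e_p}\le\ee^{sL}.
\end{equation}
By the localization formula,
\begin{equation}\label{eq:DH}
\sum_p\frac{\ee^{s\nu_p}}{e_p}=\frac{s^n}{n!}\int_M\ee^{s\nu}\omega^n .
\end{equation}

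Let $s\to0$ in the first inequality of \eqref{eq:main}. Since $n^n\le\ee^nn!$ and $48\,\ee<131$, this gives the first part of (a). The choice $s=n/L$ in \eqref{eq:main} gives the second part.

The same choice of $s$ gives (b), by \eqref{eq:DH} and the inequalities $\nu\ge0$ and $n!\le\ee\sqrt n\,(n/\ee)^n$. Part (c) follows from (a), because $|e_p|\le W^n$.

The $j$-th elementary symmetric function of the weights at a point has absolute value at most $(nW)^j$. By localization, every Chern number is therefore at most $(nW)^n\sum_p1/|e_p|$ in absolute value. This proves (d).
\end{proof}

\begin{theorem}\label{thm:finite}
Fix either $L$, or both $n$ and $W$. Among the circle manifolds of Theorem \ref{thm:bounds} there are only finitely many possibilities for the collection of weights at the fixed points, and for the $\ZZ[u]$-algebra $H^*_{S^1}(M;\ZZ)$ together with its equivariant Chern classes.
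\end{theorem}

\begin{proof}
By Lemma \ref{lem:LW} and Theorem \ref{thm:bounds}, the numbers $n$, $W$, $L$ and $|P|$ are all bounded. So we may fix the set $P$ and the weights. These determine the equivariant Chern classes as elements of $\ZZ^P[u]$. It remains to show that there are finitely many possibilities for the lattices $\Lambda_0,\dots,\Lambda_n\subset\ZZ^P$, since $\Lambda_k=\Lambda_n$ for $k>n$.

Take $s=1$ and $f(t)=\prod_{j=1}^L(t+j)$, so that $g_1\ge1$. By Proposition \ref{prop:compare},
\[
\sum_px_p^2\le W^n\kappa(1)\,\|x\|_1^2\qquad\text{for all }x\in V.
\]
So the Euclidean Gram determinant of $\Lambda_k$ is at most $(W^n\kappa(1))^{\operatorname{rank}\Lambda_k}D_k(1)$. By Lemma \ref{lem:det}, this is bounded in terms of the data we have fixed. By Minkowski's second theorem, $\ZZ^P$ has only finitely many sublattices of bounded covolume.
\end{proof}

\begin{corollary}\label{cor:polytope}
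Let $\TT$ be a torus and let $\Delta\subset\mathfrak t^*$ be a polytope. Consider the closed connected symplectic manifolds $M$ with $[\omega]=c_1$ that carry a Hamiltonian $\TT$-action with isolated fixed points and moment image $\Delta$. There are only finitely many possibilities for:
\begin{enumerate}[(a)]
\item the dimension of $M$ and the collection of isotropy representations at its fixed points;
\item the ring $H^*(M;\ZZ)$ together with the Chern classes;
\item the complex cobordism class of $M$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\alpha$ be a weight of such an $M$. If $\xi\in\mathfrak t$ is integral and no weight of $M$ vanishes on it, then $\xi$ generates a circle action with the same fixed points. Lemma \ref{lem:LW} gives
\[
|\alpha(\xi)|\le\max_\Delta\xi-\min_\Delta\xi .
\]
The directions of such $\xi$ are dense, so $\alpha$ lies in the difference body $\Delta-\Delta$.

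Now choose an integral $\xi$ that takes distinct values on the finitely many lattice points of $\Delta-\Delta$, which include $0$. This choice depends only on $\Delta$. For every $M$ under consideration, $\xi$ generates a circle action with isolated fixed points. The length $L$ of its moment image depends only on $\Delta$, and its weights determine those of $\TT$. Theorem \ref{thm:finite} gives (a) and, after reduction modulo $u$, also (b). Part (c) follows because Chern numbers determine the complex cobordism class.
\end{proof}

\section{Final remarks}\label{sec:final}

\subsection{Non-isolated fixed points}
The hypothesis on the fixed set cannot be dropped. The construction of \cite{FP} gives closed monotone manifolds $X$ of a fixed dimension and of unbounded volume, as explained in \cite{KSZ}. The products $X\times S^2$, with the circle rotating the second factor, all have moment image $[-1,1]$.

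\subsection{Bounds in terms of the dimension alone}
Restricting a torus action to different circles makes $L$ and $W$ arbitrarily large on one and the same manifold. To answer Question (A) of \cite{KSZ} in full by our method, it would suffice to show that every circle action as in Theorem \ref{thm:bounds} can be replaced by one with weights bounded in terms of $n$, on a monotone manifold with the same Chern numbers. We do not know whether this is possible.

\subsection{Other symplectic classes}
Section \ref{sec:est} uses only the integrality of the numbers $\nu_p$ and the conclusion of Proposition \ref{prop:pol}. Monotonicity enters that proposition by making the connection of Proposition \ref{prop:N} algebraic, so that Theorem \ref{thm:M} applies. It would be interesting to know whether Proposition \ref{prop:pol} holds for every integral symplectic class. The bounds of Theorem \ref{thm:bounds} that are expressed in terms of $L$ would then hold for all such classes.

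\begin{thebibliography}{99}

\bibitem{atiyah} M.~Atiyah, \emph{Convexity and commuting Hamiltonians}, Bull. London Math. Soc. 14 (1982).

\bibitem{AB} M.~Atiyah and R.~Bott, \emph{The moment map and equivariant cohomology}, Topology 23 (1984).

\bibitem{BMO} A.~Braverman, D.~Maulik and A.~Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. 227 (2011).

\bibitem{cattani} E.~Cattani, \emph{Mixed Lefschetz theorems and Hodge--Riemann bilinear relations}, Int. Math. Res. Not. (2008), arXiv:0707.1352.

\bibitem{CL} B.~Chen and A.-M.~Li, \emph{Symplectic virtual localization of Gromov--Witten invariants}, arXiv:math/0610370.

\bibitem{cho} Y.~Cho, \emph{Classification of six dimensional monotone symplectic manifolds admitting semifree circle actions}, arXiv:1912.13172.

\bibitem{delzant} T.~Delzant, \emph{Hamiltoniens p\'eriodiques et images convexes de l'application moment}, Bull. Soc. Math. France 116 (1988).

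\bibitem{FP} J.~Fine and D.~Panov, \emph{Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. 14 (2010).

\bibitem{GHS} L.~Godinho, F.~von Heymann and S.~Sabatini, \emph{12, 24 and beyond}, Adv. Math. 319 (2017).

\bibitem{GLS} L.~Godinho, N.~Lindsay and S.~Sabatini, \emph{On a symplectic generalization of a Hirzebruch problem}, arXiv:2403.00949.

\bibitem{GMP} E.~Gonz\'alez, C.~Y.~Mak and D.~Pomerleano, \emph{Affine nil-Hecke algebras and quantum cohomology}, arXiv:2202.05785.

\bibitem{GSch} P.~Griffiths and W.~Schmid, \emph{Locally homogeneous complex manifolds}, Acta Math. 123 (1969).

\bibitem{GS} V.~Guillemin and S.~Sternberg, \emph{Convexity properties of the moment mapping}, Invent. Math. 67 (1982).

\bibitem{hirschi} A.~Hirschi, \emph{Properties of Gromov--Witten invariants defined via global Kuranishi charts}, arXiv:2312.03625.

\bibitem{iritani} H.~Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).

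\bibitem{fourier} H.~Iritani, \emph{Fourier analysis of equivariant quantum cohomology}, arXiv:2501.18849.

\bibitem{kirwan} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem{KMM} J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992).

\bibitem{KSZ} P.~Konstantis, S.~Sabatini and L.~Zoller, \emph{Finiteness and boundedness of positive monotone Hamiltonian GKM$_3$ spaces}, arXiv:2606.28768.

\bibitem{LJ} T.~Liebenschutz-Jones, \emph{Shift operators and connections on equivariant symplectic cohomology}, arXiv:2104.01891.

\bibitem{tame} T.~Mochizuki, \emph{Asymptotic behaviour of tame nilpotent harmonic bundles with trivial parabolic structure}, J. Differential Geom. 62 (2002).

\bibitem{wild} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).

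\bibitem{seidel} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem{simpson} C.~Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).

\bibitem{tolman} S.~Tolman, \emph{On a symplectic generalization of Petrie's conjecture}, Trans. Amer. Math. Soc. 362 (2010).

\end{thebibliography}

\end{document}
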